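# Self-similar solutions of the two-dimensional Euler equations for all homogeneous measure vorticities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<\alpha<2$ and every divergence-free, $(1-\alpha)$-homogeneous velocity on $\mathbb R^2$ whose vorticity is a signed Radon measure, we construct a self-similar weak solution of the incompressible Euler equations in $C([0,\infty);L^2_{\rm loc})$. No size, sign or symmetry condition is imposed. Locally integrable vorticity is transported by a measure-preserving flow. Vorticity carried by finitely many rays remains on finitely many locally rectifiable curves. Existence for general data was previously known only for $1<\alpha<2$ and angular vorticity in $L^{2/\alpha}(\mathbb S^1)$.

## 1. Introduction

Fix $0<\alpha<2$ and put $\mu=1/\alpha$ and $\kappa=2\mu-1>0$. We seek solutions of
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0$$
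on $\mathbb R^2$ of the form
$$u(t,x)=t^{\mu-1}U(t^{-\mu}x),\qquad \langle\omega(t),\phi\rangle=t^{\kappa}\int\phi(t^\mu y)\,d\Omega(y), \tag{1.1}$$
where $\omega=\operatorname{curl}u$ and $\Omega=\operatorname{curl}U$. A divergence-free $u\in L^2_{\rm loc}([0,\infty)\times\mathbb R^2)$ is a *weak solution* with datum $u_0$ if
$$\int_0^\infty\!\!\int (u\cdot\partial_t\Phi+u\otimes u:\nabla\Phi)\,dx\,dt+\int u_0\cdot\Phi(0)\,dx=0$$
for all divergence-free $\Phi\in C_c^\infty([0,\infty)\times\mathbb R^2)$.

Call $u_0\in L^1_{\rm loc}$ *admissible* if it is divergence-free and homogeneous of degree $1-\alpha$, and $\omega_0=\operatorname{curl}u_0$ is a locally finite signed measure. Then
$$\langle\omega_0,\phi\rangle=\int_{\mathbb S^1}\int_0^\infty\phi(r\theta)\,r^{1-\alpha}\,dr\,dh(\theta)$$
for a finite signed measure $h$; informally, $\omega_0=r^{-\alpha}h(\theta)$. Moreover $u_0=\nabla^\perp(r^{2-\alpha}g)$ with $g''+(2-\alpha)^2g=h$. Thus $g$ is Lipschitz and $u_0\in L^2_{\rm loc}$.

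If $\alpha\ne1$, every $h$ corresponds to exactly one admissible $u_0$. If $\alpha=1$, the measures that occur are those with $\int\theta\,dh=0$, and they determine $u_0$ up to a constant.

### Previous results

Choi [3] constructed self-similar solutions for $1<\alpha<2$ and all admissible $u_0$ that are $C^1$ away from the origin; his parameter is $a=\alpha-1$. The best large-data result I know is that of Hou, Qin, Song and Zhang [9], which covers
$$1<\alpha<2,\qquad h\in L^{2/\alpha}(\mathbb S^1).$$
Both proofs rest on the $L^{2/\alpha,\infty}$ norm of the vorticity. This norm is finite exactly when $h\in L^{2/\alpha}$, and it makes the Biot–Savart integral converge only when $\alpha>1$.

Outside this range there are special steady solutions (see [5]) and perturbative constructions near a radial vortex [8, 15, 4]. In particular, Shao, Wei and Zhang [15] treat all $0<\alpha<2$ and measures $h$, under rotational symmetry and a dominance condition. In [16] they construct spiral vortex sheets from $m$ equal, equally spaced rays, for large $m$.

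Without self-similarity, weak solutions with compactly supported $H^{-1}$ measure vorticity are due to Delort [6] when the singular part has one sign. A recent preprint of Li [11] treats arbitrary signs by convex integration. Those solutions have $L^1$ vorticity for $t>0$, so an initial sheet does not remain a sheet.

### The result

**Theorem 1.** *Let $0<\alpha<2$ and let $u_0$ be admissible. There is a divergence-free $U\in L^2_{\rm loc}(\mathbb R^2)$, whose curl $\Omega$ is a Radon measure without atoms, such that the fields (1.1) have the following properties.*

**(a)** *$u$ is a weak solution with datum $u_0$, and $u\in C([0,\infty);L^2_{\rm loc})$ with $u(0)=u_0$. For all $R,t>0$,*
$$|\omega(t)|(B_R)\le C(\alpha,u_0)\,(R+t^\mu)^{2-\alpha}.$$
*If $h\ge0$, then $\Omega\ge0$. If $\alpha>1$, then $U=K*\Omega$, where $K(y)=y^\perp/(2\pi|y|^2)$.*

**(b)** *Suppose $h\in L^1(\mathbb S^1)$. Then $u$ has a flow $\mathcal X_t$, $t\geq0$, of almost everywhere invertible measure-preserving maps, with $\mathcal X_0=\mathrm{id}$ and $\omega(t)\circ\mathcal X_t=\omega_0$. The vorticity is a renormalized solution of $\partial_t\omega+u\cdot\nabla\omega=0$. If $h\in L^p$ with $1\le p<2/\alpha$, then $\omega\in C([0,\infty);L^p_{\rm loc})$.*

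**(c)** *Suppose $h=\sum_{j=1}^kc_j\delta_{\theta_j}$, with distinct $\theta_j\in\mathbb S^1$ and $c_j\neq0$. Then there are continuous curves $\gamma_j:(0,\infty)\to\mathbb R^2$ with $\gamma_j(s)/s\to\theta_j$ as $s\to\infty$ and*
$$\int\phi\,d\Omega=\sum_{j}c_j\int_0^\infty\phi(\gamma_j(s))\,s^{1-\alpha}\,ds,\qquad \phi\in C_c(\mathbb R^2). \tag{1.2}$$
*For some $s_j\ge0$, the curve $\gamma_j$ is in $H^1_{\rm loc}(s_j,\infty)$ and is constant on $(0,s_j]$. If the $c_j$ have one sign, then all $s_j=0$. In every case $\Omega$ is concentrated on $k$ locally rectifiable curves.*

The theorem goes beyond [3, 9] in three ways.

1. **The exponent.** The range $1<\alpha<2$ becomes $0<\alpha<2$. The case $\alpha=1$ includes the incompressible Riemann problem, in which a divergence-free $u_0$ is constant on each of finitely many sectors.
2. **The data.** The class $L^{2/\alpha}$ becomes the class of all signed measures. Lagrangian transport holds down to $h\in L^1$.
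3. **Vortex sheets.** Part (c) covers every admissible finite configuration of rays. This includes Kaden's single semi-infinite sheet [10] ($k=1$, $\alpha=3/2$) and two-branched data of the type computed by Pullin [13].

For $1<\alpha<2$ and $h\in L^{2/\alpha}$, part (b) shows that $\Omega$ is equimeasurable with $\omega_0$. The Lorentz bounds on $U$, $\nabla U$ and the pressure then follow as in [3], so Theorem 1 recovers the earlier existence theorems.

I do not claim uniqueness. In (c), I do not claim that the curves are injective, have spiral asymptotics, or solve the Birkhoff–Rott equation pointwise.

### Method

Two estimates replace the Lorentz bound.

- A winding-number argument bounds the distance travelled by *every* orbit of a steady planar field in terms of the total vorticity (Section 3). This propagates the bound $|\Omega|(B_R)\lesssim R^{2-\alpha}$.
- The Bernoulli pressure is bounded pointwise by the square of a Riesz potential of $|\Omega|$. This controls the cubic energy flux through most circles, and self-similarity turns the flux bound into an energy bound (Section 6).

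The idea of a Lagrangian fixed point with smoothing in similarity variables is from [9]. Our smoothing is the filter of the averaged Euler equations [12, 1]. We use the symmetrization of Delort and Schochet [6, 14]. Section 7 is a version of DiPerna and Majda's concentration-cancellation for steady flows [7]. Part (b) uses the flow theory of Bouchut and Crippa [2].

## 2. Preliminaries

Fix a radial $\zeta\in C_c^\infty(B_3;[0,1])$ equal to $1$ on $B_2$, and let $\zeta_R=\zeta(\cdot/R)$. We write $\|\sigma\|$ for the total variation of a measure. In Sections 2–4, constants $C$ depend only on $\alpha$.

For $\ell>0$, let $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$ be the fundamental solution of $1-\ell^2\Delta$. The function $\eta$ is positive and radial, has integral one and a logarithmic singularity, and decays exponentially. Put $K_0=K$ and
$$K_\ell(y)=(\eta_\ell*K)(y)=K(y)\int_{B_{|y|/\ell}}\eta .$$
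For $\ell>0$ this kernel is odd, bounded and log-Lipschitz. For all $\ell\geq0$ we have $|K_\ell|\le|K|$ and
$$|K_\ell(y)|\le\frac{C}{\ell+|y|},\qquad |\nabla K_\ell(y)|\le\frac{C}{|y|(\ell+|y|)},\qquad |K_\ell-K|(y)\le\frac{C\ell}{|y|(\ell+|y|)}. \tag{2.1}$$
For $\ell>0$, a compactly supported measure $\sigma$ and a Lipschitz field $\Phi$, oddness gives
$$\int\Phi\cdot(K_\ell*\sigma)\,d\sigma=\frac12\iint(\Phi(y)-\Phi(z))\cdot K_\ell(y-z)\,d\sigma(y)\,d\sigma(z). \tag{2.2}$$
This is at most $\operatorname{Lip}(\Phi)\|\sigma\|^2$ in absolute value.

Let $A\in(0,1]$, to be fixed in Proposition 4. Let $\mathcal M$ be the set of signed Radon measures $\nu$ with
$$|\nu|(B_R)\le AR^{2-\alpha}\qquad\text{for all }R\ge1.$$
With the topology of convergence against $C_c(\mathbb R^2)$, it is convex, compact and metrizable.

Put $\chi=0$ if $\alpha>1$ and $\chi=1-\zeta$ if $\alpha\le1$. For $\nu\in\mathcal M$ and $0\le\ell\le1$, define
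$$\mathcal B_\ell\nu(y)=\int\big[K_\ell(y-z)+\chi(z)K(z)\big]\,d\nu(z).$$
The next lemma shows that this converges. These fields are divergence-free, $\operatorname{curl}\mathcal B_0\nu=\nu$, and $(1-\ell^2\Delta)\mathcal B_\ell\nu=\mathcal B_0\nu$.

**Lemma 2.** *For $R\ge1$, on $\overline B_R$,*
$$\mathcal B_\ell\nu=K_\ell*(\zeta_R\nu)+E,\qquad |E|\le CAR^{1-\alpha/2},\qquad|\nabla E|\le CAR^{-\alpha}. \tag{2.3}$$
*Let $\nu_n\to\nu$ in $\mathcal M$. For fixed $\ell>0$, $\mathcal B_\ell\nu_n\to\mathcal B_\ell\nu$ locally uniformly. If $0\le\ell_n\to0$, then $\mathcal B_{\ell_n}\nu_n\to\mathcal B_0\nu$ in $L^1_{\rm loc}$, and the remainders $E$ converge uniformly on $\overline B_R$.*

*Proof.* If $\alpha>1$, the integrand defining $E$ is bounded by $C|z|^{-1}1_{|z|\ge2R}$. If $\alpha\le1$, it equals
$$(1-\zeta_R(z))\big(K_\ell(y-z)+K(z)\big)+(\zeta_R-\zeta)(z)K(z),$$
which is bounded by $CR|z|^{-2}1_{|z|\ge2R}+C|z|^{-1}1_{2\le|z|\le3R}$. In both cases its $y$-gradient is bounded by $C|z|^{-2}1_{|z|\ge2R}$. Summing over dyadic annuli gives $|E|\le CAR^{1-\alpha}\log(2R)$ and $|\nabla E|\le CAR^{-\alpha}$. This proves (2.3).

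The tails of these integrals are uniformly small. Hence the remainders converge pointwise, and then uniformly by equicontinuity. For fixed $\ell>0$, the terms $K_\ell*(\zeta_R\nu_n)$ also converge pointwise and are equicontinuous. For the last assertion, use that $z\mapsto K(\cdot-z)$ is continuous into $L^1(B_R)$ and that $K_{\ell_n}\to K$ in $L^1_{\rm loc}$. ∎

## 3. A speed limit for steady planar flows

Call an endpoint of an arc *accessible* if some closed half-line issuing from it meets the arc only at that point. If an endpoint is a farthest point of the arc from some other point $z$, it is accessible: take the half-line pointing away from $z$.

**Lemma 3.** *Let $V=K_\ell*\sigma$, where $\ell>0$ and $\sigma$ is a compactly supported signed measure. Let $Z:[0,T]\to\mathbb R^2$ be $C^1$ with $|\dot Z-V(Z)|\le\lambda$.*

*(i) If $Z$ is injective and both its endpoints are accessible, then*
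$$\|\dot Z\|_{L^2(0,T)}\le\lambda\sqrt T+\sqrt{3\|\sigma\|}.$$

*(ii) If $Z$ solves an autonomous ODE with unique solutions, then*
$$\operatorname{diam}Z([0,T])\le\lambda T+\sqrt{3\|\sigma\|T}.$$

*Proof.* (i) Neither half-line contains the origin of the other, so they meet in at most one point. If they meet, close the arc with the two segments leading to that point. Otherwise follow both half-lines out to a large circle and join them by an arc of that circle. In both cases we obtain a Jordan curve, whose winding number about any point off it is $0$ or $\pm1$.

The increment of $\arg(\cdot-z)$ has absolute value at most $\pi$ along a segment, and at most $2\pi$ along a circular arc. So for almost every $z$, its increment $\Theta(z)$ along $Z$ satisfies $|\Theta(z)|\le6\pi$.

Write $V=K*f$ with $f=\eta_\ell*\sigma\in L^1\cap L^3$. Since $|K|*|f|$ is bounded, Fubini's theorem gives
$$\Big|\int_0^TV(Z)\cdot\dot Z\,ds\Big|=\frac1{2\pi}\Big|\int\Theta(z)f(z)\,dz\Big|\le3\|\sigma\|.$$
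Thus $S=\|\dot Z\|_{L^2}$ satisfies $S^2\le3\|\sigma\|+\lambda\sqrt T\,S$, which proves (i).

(ii) Assume the diameter is positive. Choose $s_0<s_1$ realizing it, with $s_1-s_0$ minimal. Then $Z$ is injective on $[s_0,s_1]$. Otherwise the orbit would be periodic with a period at most $s_1-s_0$, and we could subtract this period from $s_1$.

Each endpoint of this subarc is farthest from the other, so both are accessible. Apply (i) and the Cauchy–Schwarz inequality. ∎

## 4. Approximate profiles

Let $N\ge2$, $\ell=1/N$ and $\nu\in\mathcal M$. Write $\mathcal B_\ell\nu=\nabla^\perp\Psi$ with $\Psi(0)=0$, and set
$$\widehat U=\nabla^\perp(\zeta_N\Psi).$$
This field is log-Lipschitz and divergence-free, is supported in $B_{3N}$, and equals $\mathcal B_\ell\nu$ on $B_{2N}$. We claim that for every $R\geq1$, on $\overline B_R$,
$$\widehat U=\zeta_N\,K_\ell*(\zeta_R\nu)+O(AR^{1-\alpha/2}), \tag{4.1}$$
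$$\widehat U=K_\ell*(\zeta_N\zeta_R\nu)+O(AR^{1-\alpha/2}). \tag{4.2}$$

Integrate (2.3), with radius $3N$, along segments from the origin. By (2.1),
$$|\Psi|\le CAN^{2-\alpha}\log N+CAN^{2-\alpha/2}\le CAN^{2-\alpha/2}\quad\text{on }B_{3N}.$$
Thus $\Psi\nabla^\perp\zeta_N=O(AN^{1-\alpha/2})$. This term vanishes on $\overline B_R$ unless $R>2N$, so (4.1) follows from (2.3).

For $R\le3N$, (4.2) follows from (4.1) and the bound
$$|(\zeta_N(y)-\zeta_N(z))K_\ell(y-z)|\le C/N.$$
For $R\geq3N$ we have $\zeta_N\zeta_R=\zeta_N$. On $B_{3N}$ use the case $R=3N$. Outside $B_{3N}$ we have $\widehat U=0$, and the same kernel bound gives $|K_\ell*(\zeta_N\nu)|\le CAN^{1-\alpha}$. This proves (4.2).

If $\Phi$ is Lipschitz and supported in $B_R$, apply (4.1) with radius $\min(R,3N)$, and apply (2.2) to $\zeta_N\Phi$. This gives
$$\Big|\int\Phi\cdot\widehat U\,d\nu\Big|\le C\big(\|\Phi\|_\infty+R\operatorname{Lip}\Phi\big)R^{3-3\alpha/2}. \tag{4.3}$$

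Let $Y_\tau$, $\tau\in\mathbb R$, be the flow of $\widehat U(y)-\mu y$. It consists of homeomorphisms that multiply area by $e^{-2\mu\tau}$. By (4.2) and Lemma 3(ii), an orbit segment of duration $T$ contained in $\overline B_r$, $r\ge1$, has diameter at most
$$r\big[\mu T+CA^{1/2}r^{-\alpha/2}(T+\sqrt T)\big]. \tag{4.4}$$

**Proposition 4.** *One can fix $A=A(\alpha)$ so that, for all $N\geq 2$ and $\nu\in\mathcal M$,*
$$|Y_\tau(y)|\le R(1+R^{-\alpha/3})\,e^{\mu|\tau|}\qquad(R\ge1,\ |y|\le R,\ \tau\in\mathbb R). \tag{4.5}$$

*Proof.* Put $r_0=R$, $\varepsilon_j=A^{1/3}r_j^{-\alpha/3}\le1$ and $r_{j+1}=(1+\varepsilon_j)r_j$. Then $r_j\to\infty$, and
$$\varepsilon_j-\varepsilon_{j+1}=\varepsilon_j\big(1-(1+\varepsilon_j)^{-\alpha/3}\big)\ge \varepsilon_j^2/C.$$
Hence $\sum_j\varepsilon_j^2\le C\varepsilon_0$.

Follow the orbit of $y$ in either time direction. If it reaches radius $r_{j+1}$, let $T_j$ be the time between its first visits to the radii $r_j$ and $r_{j+1}$. By (4.4),
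$$\frac{\varepsilon_j}{1+\varepsilon_j}\le\mu T_j+C\varepsilon_j^{3/2}\big(T_j+\sqrt{T_j}\big).$$
If $\mu T_j\le\varepsilon_j$, the last term is at most $C\varepsilon_j^2$. So in all cases
$$\log(r_{j+1}/r_j)\le\varepsilon_j\le\mu T_j+C\varepsilon_j^2.$$
If $r_j\le|Y_\tau(y)|<r_{j+1}$, summing over the completed crossings gives
$$\log\big(|Y_\tau(y)|/R\big)\le\varepsilon_j+\mu|\tau|+C\varepsilon_0\le\mu|\tau|+C_1A^{1/3}R^{-\alpha/3}.$$
Choose $A$ with $C_1A^{1/3}\le1/2$, and use $e^{x/2}\le1+x$ on $[0,1]$. ∎

The symmetry $u\mapsto\lambda u(\lambda t,x)$, $\lambda>0$, preserves self-similarity and multiplies the datum by $\lambda$. We therefore assume from now on that
$$|\omega_0|(B_1)\le A/4.$$

For $x\ne0$ define
$$X(x)=Y_\tau(e^{\mu\tau}x),\qquad\text{for any $\tau$ with } e^{\mu\tau}|x|\ge3N.$$
This does not depend on $\tau$, because $\widehat U=0$ outside $B_{3N}$. The map $X$ is continuous, injective and area-preserving, and it is the identity outside $B_{3N}$. Hence its image has full measure. Also
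$$Y_\tau(X(x))=X(e^{-\mu\tau}x). \tag{4.6}$$
Applying (4.5) to $e^{\mu\tau}x=Y_{-\tau}(X(x))$, with $\tau$ large, gives
$$|X(x)|\le R,\ R\ge1\quad\Longrightarrow\quad|x|\le R(1+R^{-\alpha/3})\le2R. \tag{4.7}$$

Consequently $|X_\#\omega_0|(B_R)\le\frac A4(2R)^{2-\alpha}\le AR^{2-\alpha}$. So $\nu\mapsto X_\#\omega_0$ maps $\mathcal M$ to itself.

This map is continuous. If $\nu_n\to\nu$, the fields $\widehat U$ converge uniformly by Lemma 2. Uniqueness for the limiting ODE makes the maps $X$ converge pointwise. Then (4.7) allows dominated convergence.

The Schauder–Tychonoff theorem now gives a fixed point
$$\Omega_N=(X_N)_\#\omega_0\in\mathcal M.$$
Let $\widehat U_N$ and $Y^N$ be the associated field and flow, and put
$$U_N=\mathcal B_{1/N}\Omega_N,\qquad W_N=\mathcal B_0\Omega_N.$$
By (4.6) and homogeneity, $\int\phi\circ Y^N_\tau\,d\Omega_N=e^{\kappa\tau}\int\phi\,d\Omega_N$. Differentiating at $\tau=0$ gives
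$$\int\widehat U_N\cdot\nabla\phi\,d\Omega_N=\int(\kappa\phi+\mu y\cdot\nabla\phi)\,d\Omega_N,\qquad\phi\in C_c^\infty. \tag{4.8}$$
Put $L=(\mu-1)-\mu\,y\cdot\nabla$. The right side of (4.8) is $\langle\operatorname{curl}LW_N,\phi\rangle$, so
$$\operatorname{curl}\big(LW_N+U_N^\perp\Omega_N\big)=0\quad\text{in }B_{2N}. \tag{4.9}$$

From now on $N\to\infty$ along a sequence for which $\Omega_N\to\Omega$ in $\mathcal M$. Set $U=\mathcal B_0\Omega$, and define $u,\omega$ by (1.1). By Lemma 2, the fields $U_N$, $W_N$ and $\widehat U_N$ all converge to $U$ in $L^1_{\rm loc}$.

The mass bound, the sign assertion and the Biot–Savart formula in Theorem 1(a) hold by construction.

## 5. The initial datum in $L^1_{\rm loc}$

Define $\omega_N(t)$ from $\Omega_N$ as in (1.1). For $\phi\in C_c^\infty$ and $0<t\le1$, (4.8) and (4.3) give
$$\Big|\frac d{dt}\langle\omega_N(t),\phi\rangle\Big|=t^{\kappa-1}\Big|\int\widehat U_N\cdot\nabla\big[\phi(t^\mu\cdot)\big]\,d\Omega_N\Big|\le C_\phi t^{-1/2}.$$
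Since $\Omega_N-\omega_0$ has finite mass and $\kappa>0$, we have $\omega_N(t)\to\omega_0$ as $t\to0$. Integrating in time and letting $N\to\infty$, we obtain
$$|\langle\omega(t)-\omega_0,\phi\rangle|\le C_\phi t^{1/2}. \tag{5.1}$$
Also $\omega(t)\in\mathcal M$ for $t\le1$. By Lemma 2, $\mathcal B_0\omega(t)\to\mathcal B_0\omega_0$ in $L^1_{\rm loc}$.

Scaling gives $u(t)=\mathcal B_0\omega(t)+c(t)$, where $c=0$ if $\alpha>1$. If $\alpha\le1$, then
$$c(t)=t^{\mu-1}\int\big(\zeta(t^\mu z)-\zeta(z)\big)K(z)\,d\Omega(z)=-\mu t^{\mu-1}\int_t^1s^{-\mu}\langle\omega(s),\Phi_0\rangle\,ds,$$
where $\Phi_0=(z\cdot\nabla\zeta)K\in C_c^\infty$. If $\alpha<1$, then $\mu>1$, and $c(t)$ converges as $t\to0$ by (5.1). If $\alpha=1$, then $\langle\omega_0,\Phi_0\rangle=0$ because $\int\theta\,dh=0$, and (5.1) again gives convergence.

So $u(t)\to u_*$ in $L^1_{\rm loc}$. By self-similarity, $u_*$ is homogeneous of degree $1-\alpha\in(-1,1)$. It has the same divergence and curl as $u_0$, so $u_*-u_0$ is harmonic. Hence $u_*=u_0$ if $\alpha\ne1$, and $u_*=u_0+c_*$ for a constant $c_*$ if $\alpha=1$.

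In the latter case we prove the theorem for the datum $u_*$. The Galilean transformation $u(t,x+c_*t)-c_*$ then gives it for $u_0$, with profile $U(\cdot+c_*)-c_*$. We may therefore assume
$$u(t)\to u_0\quad\text{in }L^1_{\rm loc}\quad\text{as }t\to0. \tag{5.2}$$

## 6. Local energy

**Proposition 5.** *$U\in L^2_{\rm loc}$, and $u(t)\to u_0$ in $L^2_{\rm loc}$ as $t\to0$.*

*Proof.* Let $0<t\le1$ and $N\ge4t^{-\mu}$. Put
$$v=t^{\mu-1}U_N(t^{-\mu}\cdot),\qquad w=t^{\mu-1}W_N(t^{-\mu}\cdot),\qquad \sigma=\zeta_8\,\omega_N(t),\qquad\epsilon=t^\mu/N,$$
$$\delta=\|v-u_0\|_{L^1(B_8)}+\|w-u_0\|_{L^1(B_8)},\qquad J(y)=1+\int\frac{d|\sigma|(z)}{|y-z|}.$$
In this proof, constants depend only on $\alpha$, $u_0$ and an upper bound for $\delta$.

We have $w=v-\epsilon^2\Delta v$ and $\|\sigma\|\le C$. Rescaling (2.3) gives, on $B_8$,
$$v=K_\epsilon*\sigma+E,\qquad w=K*\sigma+E',\qquad|\nabla E|+|\nabla E'|\le C.$$
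The bound on $\delta$ bounds $E$ and $E'$ in $L^1(B_8)$, and hence uniformly. By (2.1),
$$|v|+|w|+\epsilon|\nabla v|\le CJ\ \text{ on }B_8,\qquad\|\epsilon\nabla v\|_{L^1(B_8)}\le C\epsilon\log(2/\epsilon). \tag{6.1}$$
By (4.9), there is a distribution $\Pi$, the Bernoulli pressure, such that
$$Lw+t\,v^\perp\sigma+\nabla\Pi=0\quad\text{in }B_8. \tag{6.2}$$

*Step 1: a pointwise pressure bound.* Set
$$\Pi_1(y)=\int K(y-z)\cdot v(z)\,\zeta_2(z)\,d\sigma(z).$$
Then $\Pi_1\in L^{3/2}_{\rm loc}$ and $\Delta\Pi_1=-\operatorname{div}(\zeta_2v^\perp\sigma)$. Since $\operatorname{div}Lw=0$, the function $\Pi_2=\Pi-t\Pi_1$ is harmonic in $B_4$.

The contribution of $E$ to $\Pi_1$ is at most $CJ$. At points where $J(y)<\infty$, the remaining contribution equals
$$\frac12\iint\big[\zeta_2(z)K(y-z)-\zeta_2(z')K(y-z')\big]\cdot K_\epsilon(z-z')\,d\sigma(z)\,d\sigma(z').$$
Now use $|K_\epsilon(z-z')|\le|z-z'|^{-1}$, the Lipschitz bound on $\zeta_2$, and the identity
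$$|K(y-z)-K(y-z')|=\frac{|z-z'|}{2\pi|y-z|\,|y-z'|}.$$
They give $|\Pi_1|\le CJ^2$.

Let $\varphi\in C_c^\infty(B_1)$ be radial with integral one. Since $Lu_0=0$, the mean value property gives, on $B_3$,
$$\nabla\Pi_2=-\varphi*L(w-u_0)-t\,\varphi*(v^\perp\sigma)-t\,\nabla\varphi*\Pi_1.$$
The first term is $O(\delta)$. The components of the other two have the form $t\int\Phi\cdot v\,d\sigma$, with $\Phi$ supported in $B_6$ and bounded in $C^1$. They are $O(t)$ by (2.2). Normalizing $\Pi_2(0)=0$, we conclude that
$$|\Pi|\le C(tJ^2+\delta)\quad\text{on }B_3. \tag{6.3}$$

*Step 2: the energy identity.* On $B_3$ we have $w,\Pi\in L^{3/2}$. By elliptic regularity, $v\in W^{2,3/2}\subset W^{1,6}\cap C^0$ there. We may therefore test (6.2) with $\phi v$, where $\phi\in C_c^\infty(B_3)$. The measure term vanishes because $v^\perp\cdot v=0$. With $D=y\cdot\nabla$, we get
$$\int\phi\big[(3\mu-1)v\cdot w+\mu\,w\cdot Dv\big]+\int\big[\mu(v\cdot w)y-\Pi v\big]\cdot\nabla\phi=0.$$
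Substitute $w=v-\epsilon^2\Delta v$ in the first integral, and use
$$v\cdot\Delta v=\partial_j(v\cdot\partial_jv)-|\nabla v|^2,\qquad v\cdot Dv=\tfrac12\operatorname{div}(y|v|^2)-|v|^2,$$
$$\Delta v\cdot Dv=\partial_j\big(\partial_jv\cdot Dv-\tfrac12y_j|\nabla v|^2\big).$$
The result is
$$\kappa|v|^2+(3\mu-1)\epsilon^2|\nabla v|^2=\operatorname{div}F,$$
where
$$F_j=\mu y_j\big(v\cdot w-\tfrac12|v|^2\big)-\Pi v_j+\epsilon^2\Big[(3\mu-1)v\cdot\partial_jv+\mu\,\partial_jv\cdot Dv-\tfrac\mu2y_j|\nabla v|^2\Big].$$
Here $F\in L^1(B_3)$ and $3\mu-1>0$. Testing with radial functions shows that, for almost every $r\in(1,2)$,
$$\kappa\int_{B_r}|v|^2\le\int_{\partial B_r}F\cdot\frac yr\,d\mathcal H^1. \tag{6.4}$$
By (6.1) and (6.3), $|F|\le CJ^3$.

*Step 3: good circles.* Let $1<r<2$ and $y\in\partial B_r$. Then $|y-z|\ge c\,(|r-|z||+\vartheta)$, where $\vartheta\in[0,\pi]$ is the angle between $y$ and $z$. Therefore
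$$\big\||\cdot-z|^{-1}\big\|_{L^4(\partial B_r)}\le C\,|r-|z||^{-3/4}.$$
The right side is integrable in $r$, uniformly in $z$. Minkowski's inequality gives
$$\int_1^2\|J\|_{L^4(\partial B_r)}\,dr\le C. \tag{6.5}$$
Choosing a suitable $r$ in (6.4), we get $\|v\|_{L^2(B_1)}\le C$.

For fixed $t$, the quantity $\delta$ stays bounded as $N\to\infty$. Fatou's lemma gives $u(t)\in L^2(B_1)$. Since $t\in(0,1]$ is arbitrary, $U\in L^2_{\rm loc}$.

*Step 4: the strong trace.* Suppose that $t_n\to0$ and $\|u(t_n)-u_0\|_{L^2(B_1)}>c>0$. By (5.2) and lower semicontinuity, we can choose $N_n$ so large that the corresponding objects satisfy
$$\delta_n\to0,\qquad\epsilon_n\to0,\qquad\|v_n-u_0\|_{L^2(B_1)}>c.$$
The functions $v_n-u_0$, $w_n-u_0$, $\epsilon_n\nabla v_n$ and $\sqrt{t_n}J_n$ tend to zero in $L^1(B_3)$. Along a subsequence they do so almost everywhere. By (6.3), $F_n\to\frac\mu2|u_0|^2y$ almost everywhere in $B_3$.

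By Fubini's theorem, Fatou's lemma and (6.5), there is $r\in(1,2)$ such that:

- this convergence, and the bounds $|F_n|\le CJ_n^3$, hold almost everywhere on $\partial B_r$;
- (6.4) holds for all $n$;
- $\liminf_n\|J_n\|_{L^4(\partial B_r)}<\infty$.

Along a further subsequence, $F_n$ is bounded in $L^{4/3}(\partial B_r)$, and so converges in $L^1(\partial B_r)$. Hence
$$\limsup_n\ \kappa\int_{B_r}|v_n|^2\le\frac{\mu r}2\int_{\partial B_r}|u_0|^2=\kappa\int_{B_r}|u_0|^2.$$
The last equality holds because $\int_{B_r}|u_0|^2$ is a multiple of $r^{4-2\alpha}$. Together with $v_n\to u_0$ in $L^1$, this forces $v_n\to u_0$ in $L^2(B_r)$, a contradiction.

Thus $u(t)\to u_0$ in $L^2(B_1)$. By scaling, the same holds on every ball. ∎

Dilations are continuous on $L^2_{\rm loc}$, so $u\in C([0,\infty);L^2_{\rm loc})$. Also $\Omega$ has no atoms, because
$$\Big|\int\zeta_\rho(y-z)\,d\Omega(y)\Big|\le C\|U\|_{L^2(B_{3\rho}(z))}\to0\qquad(\rho\to0).$$

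## 7. The Euler equation

The measures $|\Omega_N|$ may concentrate even though $\Omega$ has no atoms. We show that this leaves no defect in the equation.

Fix $R\ge1$. Let $\sigma_N=\zeta_R\Omega_N$ and $\sigma=\zeta_R\Omega$, and write $U=K*\sigma+E$ on $B_R$. Along a subsequence, $|\sigma_N|$ converges weakly to a finite measure $\Lambda$. Let $z_i$ be its atoms and $a_i$ their masses. For $\phi\in C_c^\infty(B_R)$ define
$$H_\ell(y,z)=\tfrac12(\nabla\phi(y)-\nabla\phi(z))\cdot K_\ell(y-z),$$
$$Q(\phi)=\iint_{y\ne z}H_0\,d\sigma\,d\sigma+\int E\cdot\nabla\phi\,d\sigma,\qquad \mathcal D(\phi)=\int(\kappa\phi+\mu y\cdot\nabla\phi)\,d\Omega-Q(\phi).$$
By (4.8), (2.2) and Lemma 2,
$$\mathcal D(\phi)=\lim_N\iint H_{1/N}\,d\sigma_N\,d\sigma_N-\iint_{y\neq z}H_0\,d\sigma\,d\sigma.$$

Split both integrals using the cutoff $\zeta_\rho(y-z)$. The parts away from the diagonal cancel in the limit, since the kernels converge uniformly there. Near the diagonal, $|H_\ell|$ is bounded by the continuous function $\int_0^1|\nabla^2\phi(z+s(y-z))|\,ds$. The restriction of $\Lambda\otimes\Lambda$ to the diagonal is $\sum_ia_i^2\delta_{(z_i,z_i)}$. Letting $N\to\infty$ and then $\rho\to0$ gives
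$$|\mathcal D(\phi)|\le\sum_ia_i^2\,|\nabla^2\phi(z_i)|. \tag{7.1}$$

For smooth divergence-free $V$,
$$\int(\operatorname{curl}V)\,V\cdot\nabla\phi=-\int V\otimes V:\nabla\nabla^\perp\phi.$$
Apply this to mollifications of $U$ and repeat the splitting argument. The total variations are now dominated by mollifications of the atomless measure $|\sigma|$, so the diagonal contributes nothing. Since $U\in L^2_{\rm loc}$, we obtain
$$Q(\phi)=-\int U\otimes U:\nabla\nabla^\perp\phi. \tag{7.2}$$

By (7.1) and the Hahn–Banach theorem in $\ell^1$, there is a bounded sequence of symmetric matrices $S_i$ with
$$\mathcal D(\phi)=\sum_ia_i^2\,S_i:\nabla^2\phi(z_i).$$
Fix $z_j\in B_R$ and $\psi\in C_c^\infty(B_1)$, and take $\phi_\rho=\rho^2\psi((\cdot-z_j)/\rho)$. Dominated convergence gives $\mathcal D(\phi_\rho)\to a_j^2S_j:\nabla^2\psi(0)$ as $\rho\to0$. On the other hand, (7.2) gives
$$|\mathcal D(\phi_\rho)|\le C_{R,\psi}\Big(\rho+\int_{B_\rho(z_j)}|U|^2\Big)\to0.$$
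Since $\nabla^2\psi(0)$ is an arbitrary symmetric matrix, $S_j=0$. Hence $\mathcal D=0$.

By (7.2), $\mathcal D(\phi)=-\langle LU+\operatorname{div}(U\otimes U),\nabla^\perp\phi\rangle$. Since $R$ is arbitrary,
$$(\mu-1)U-\mu\,y\cdot\nabla U+\operatorname{div}(U\otimes U)+\nabla P=0$$
on $\mathbb R^2$ for a distribution $P$. So $u$ solves the Euler equations for $t>0$. Its continuity in $L^2_{\rm loc}$ at $t=0$ gives the weak formulation with datum $u_0$. This proves Theorem 1(a).

## 8. Integrable data: proof of (b)

We use the following case of the results of Bouchut and Crippa [2, Section 6].

> Let $b\in L^2((0,1)\times\mathbb R^2)$ be divergence-free and supported in a fixed ball, with $\operatorname{curl}b\in L^1((0,1)\times\mathbb R^2)$. (Then $\nabla b$ is a singular integral of an $L^1$ function.) The field $b$ has a unique forward and backward regular Lagrangian flow, whose maps preserve measure and are almost everywhere invertible. Suppose $b_n\to b$ in $L^1$, where the $b_n$ are supported in the same ball and have measure-preserving flows. Then these flows converge to that of $b$ locally in measure, uniformly in time.

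We also use a standard consequence of Lusin's theorem. If $f_n\to f$ and $T_n\to T$ locally in measure and the $T_n$ preserve measure, then $f_n\circ T_n\to f\circ T$ locally in measure.

Let $h\in L^1$ and $\xi_N=X_N^{-1}$. Then $\Omega_N=\omega_0\circ\xi_N$. By (4.7), $|\xi_N|\le2R$ on $B_R$ for $R\ge1$. So the $\Omega_N$ are locally equi-integrable, and $\Omega\in L^1_{\rm loc}$.

*Backward trajectories.* The flow of $\widehat u_N(t,x)=t^{\mu-1}\widehat U_N(t^{-\mu}x)$ backward from time one is
$$Z_N(t,y)=t^\mu Y^N_{\log t}(y).$$
By (4.6),
$$Z_N(t,X_N(x))=t^\mu X_N(t^{-\mu}x), \tag{8.1}$$
so $Z_N(0,\cdot)=\xi_N$ almost everywhere. By (4.5), $|Z_N(t,y)|\le2R$ for $y\in B_R$ and $0\le t\le1$.

By (4.1), $\|\widehat u_N(t)\|_{L^1(B_R)}\le C_Rt^{-1/2}$. Dominated convergence gives $\widehat u_N\to u$ in $L^1((0,1)\times B_R)$ for every $R$.

Fix $R\ge1$. Let $\psi_N(t)$ and $\psi(t)$ be the stream functions of $\widehat u_N(t)$ and $u(t)$ with mean zero on $B_{6R}$. Put
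$$b_N=\nabla^\perp(\zeta_{2R}\psi_N),\qquad b=\nabla^\perp(\zeta_{2R}\psi).$$
By part (a), $b$ satisfies the hypotheses of the quoted theorem. By Poincaré's inequality, $b_N\to b$ in $L^1$. Each $b_N$ is log-Lipschitz for $t>0$ and lies in $L^1_tL^\infty_x$. Its backward flow is therefore defined down to $t=0$ and preserves measure. For starting points in $B_R$, this flow is $Z_N$.

It follows that $Z_N(t,\cdot)\to Z(t,\cdot)$ locally in measure, where $Z(\cdot,y)$ is an integral curve of $u$ on $[0,1]$ for almost every $y$. On each ball, $\xi=Z(0,\cdot)$ is the restriction of an invertible measure-preserving map. So $\xi$ is essentially injective, and $\xi_\#\mathcal L^2\le\mathcal L^2$.

*No particles are lost at infinity.* Given $\rho>0$ and $R\geq\max(1,\rho)$, choose $\tau\geq0$ with $e^{-\mu\tau}R(1+R^{-\alpha/3})=\rho$. By (4.5), the sets $Y^N_\tau(B_R)$ lie in a ball independent of $N$. They have area $\pi\rho^2(1+R^{-\alpha/3})^{-2}$. By (4.6) and (4.7), $|\xi_N|\le\rho$ almost everywhere on them.

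Letting $N\to\infty$ and then $R\to\infty$ gives $|\{|\xi|\le\rho\}|\ge\pi\rho^2$. Hence $\xi_\#\mathcal L^2=\mathcal L^2$, and $\xi$ is almost everywhere invertible.

*Conclusion.* Put $\xi_t=t^\mu\xi(t^{-\mu}\cdot)$. Passing to the limit in $\Omega_N=\omega_0\circ\xi_N$ and in (8.1) gives
$$\omega(t)=\omega_0\circ\xi_t,\qquad\xi_t\circ Z(t,\cdot)=\xi.$$
Thus $\mathcal X_t=\xi_t^{-1}=Z(t,\xi^{-1}(\cdot))$ is the required flow on $[0,1]$. By scaling, $\xi_t^{-1}$ is such a flow on every $[0,T]$.

For bounded continuous $\beta$ and a test function $\phi$,
$$\int\beta(\omega(t))\,\phi(t,x)\,dx=\int\beta(\omega_0)\,\phi(t,\mathcal X_t(x))\,dx.$$
The chain rule along trajectories shows that $\beta(\omega)$ solves the transport equation with datum $\beta(\omega_0)$. This is the renormalization property.

Finally, let $h\in L^p$ with $1\le p<2/\alpha$, so that $\omega_0\in L^p_{\rm loc}$. For $t\le1\le R$ we have $|\xi_t|\le2R$ on $B_R$, and hence
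$$\|f\circ\xi_t\|_{L^p(B_R)}\le\|f\|_{L^p(B_{2R})}.$$
Since $\mathcal X_t\to\mathrm{id}$ almost everywhere as $t\to0$, the same confinement shows that $\xi_t\to\mathrm{id}$ locally in measure. Approximating $\omega_0$ by continuous functions gives $\omega(t)\to\omega_0$ in $L^p_{\rm loc}$. Continuity at positive times follows from continuity of dilations. ∎

## 9. Vortex sheets: proof of (c)

Let $\gamma_{N,j}(s)=X_N(s\theta_j)$. These curves represent $\Omega_N$ as in (1.2). By (4.6), $\tau\mapsto\gamma_{N,j}(e^{-\mu\tau})$ is an injective orbit of $Y^N$.

If $\gamma=\gamma_{N,j}$, $R\ge1$ and $|\gamma(s)|\le R$, then (4.7), (4.5) and (4.4) give
$$\begin{gathered}s\le R(1+R^{-\alpha/3}),\qquad|\gamma(s')|\le2R\max(s/s',s'/s)\quad(s'>0),\\ |\gamma(s')-\gamma(s)|\le CR\,|\log(s'/s)|^{1/2}\quad(\tfrac12\le s'/s\le2).\end{gathered} \tag{9.1}$$
So, along a subsequence, each $\gamma_{N,j}$ either tends to infinity at every $s$, or converges locally uniformly to a curve $\gamma_j$ satisfying (9.1). Let $\mathcal J$ be the set of indices of the second kind. By dominated convergence, (1.2) holds with the sum taken over $\mathcal J$.

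*No sheet is lost.* Take any $\rho_n\to\infty$. The curves $s\mapsto\gamma_j(\rho_ns)/\rho_n$, $j\in\mathcal J$, represent $\omega(\rho_n^{-\alpha})$. They satisfy (9.1) for all $R\ge1/\rho_n$, with $R^{-\alpha/3}$ replaced by $(\rho_nR)^{-\alpha/3}$.

Apply the same dichotomy. Along a subsequence we get continuous limits $g_j$, for $j$ in some $\mathcal J'\subset\mathcal J$, with $|g_j(s)|\ge s$. By (5.1), these limits represent $\omega_0$. Comparing total variations on $B_r$ gives
$$\sum_{j=1}^k|c_j|\int_0^rs^{1-\alpha}\,ds\le\sum_{j\in\mathcal J'}|c_j|\int_0^r1_{\{|g_j(s)|<r\}}\,s^{1-\alpha}\,ds\qquad(r>0).$$
This forces $\mathcal J'=\mathcal J=\{1,\dots,k\}$ and $|g_j(s)|=s$ for all $j$ and $s$. In particular, (1.2) holds.

*The asymptotic directions.* Test the representation of $\omega_0$ by the $g_j$ with products of radial and angular functions. By continuity in $s$, we obtain $\sum_jc_j\delta_{g_j(1)}=h$. Since $h$ has exactly $k$ atoms, $(g_j(1))_j$ is a weight-preserving permutation of $(\theta_j)_j$.

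So the continuous function $\rho\mapsto(\gamma_j(\rho)/\rho)_j$ is bounded as $\rho\to\infty$ and has finitely many cluster points. It therefore converges. After relabelling curves of equal weight, $\gamma_j(s)/s\to\theta_j$.

*Rectifiability.* Fix $j$. Put $z(\tau)=\gamma_j(e^{-\mu\tau})$ and $z_N(\tau)=\gamma_{N,j}(e^{-\mu\tau})$. Let $a<b$, and suppose $z$ is not constant on $[b,\infty)$. We claim that $z\in H^1(a,b)$.

Choose $b'>b$ with $d=\frac13|z(b')-z(b)|>0$. Since $|z(\tau)|\to\infty$ as $\tau\to-\infty$, we can choose $a'<a$ with $|z(a')|>\max_{[a,b']}|z|$. For large $N$, we have $|z_N(b')-z_N(b)|\ge2d$, and the maximum of $|z_N|$ on $[a',b']$ is attained at some $\tau_0<a$.

As long as $\tau_i\le b$, let $\tau_{i+1}$ maximize $|z_N(\cdot)-z_N(\tau_i)|$ on $[\tau_i,b']$. This interval contains $b$ and $b'$, so
$$|z_N(\tau_{i+1})-z_N(\tau_i)|\ge d.$$
By equicontinuity, the number of steps needed to pass $b$ is bounded independently of $N$.

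The point $z_N(\tau_0)$ is farthest from the origin on $z_N([a',b'])$. For $i\geq1$, the point $z_N(\tau_i)$ is farthest from $z_N(\tau_{i-1})$ on $z_N([\tau_{i-1},b'])$. Hence every subarc $z_N|_{[\tau_i,\tau_{i+1}]}$ has accessible endpoints.

These subarcs lie in a fixed ball. By (4.2) and Lemma 3(i), $\|\dot z_N\|_{L^2(\tau_i,\tau_{i+1})}$ is bounded independently of $N$. So $z_N$ is bounded in $H^1(a,b)$, which proves the claim.

Let $s_j$ be the supremum of those $s$ for which $\gamma_j$ is constant on $(0,s]$, with $s_j=0$ if there are none. The claim gives $\gamma_j\in H^1_{\rm loc}(s_j,\infty)$. If the $c_j$ have one sign, then $s_j>0$ would produce an atom of $\Omega$, so $s_j=0$. In every case, since $\Omega$ has no atoms, it is concentrated on $\bigcup_j\gamma_j((s_j,\infty))$. This completes the proof of Theorem 1. ∎
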